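\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\Fb}{\overline{F}}
\newcommand{\ub}{\overline{u}}
\newcommand{\ab}{\overline{a}}
\newcommand{\qb}{\overline{q}}
\newcommand{\Sb}{\overline{S}}

\begin{document}

\title{Gaussian Fluctuations in the Stochastic Homogenization of Fully Nonlinear Uniformly Parabolic Equations}
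\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the size and the law of the random part of the homogenization error for fully nonlinear uniformly parabolic equations in spatio-temporal media. The operator need not be convex or differentiable, and its solutions need not be classical. The medium is generated by independent random variables and contains an additive noise of finite Fisher information, which may be arbitrarily weak. We show that the effective operator is then continuously differentiable. When the homogenized solution is classical, we prove that $\ve^{-(d+2)/2}(u^\ve-\EE u^\ve)$ converges in law to the solution of the linearized effective equation driven by a nondegenerate space-time white noise. The main step is a homogenization theorem for small differences of solutions, in which a coupling argument replaces the differentiation of the equation.
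\end{abstract}

\maketitle

\section{Introduction}
We study the fluctuations of the solutions $u^\ve=u^\ve(x,t,\om)$ of
\begin{equation}\label{hom}
\begin{cases}
u^\ve_t-F(D^2u^\ve,x/\ve,t/\ve^2,\om)=0&\text{in }\RR^d\times(0,T],\\
u^\ve(\cdot,0)=g&\text{in }\RR^d,
\end{cases}
\end{equation}
where $F$ is a random uniformly elliptic operator. Lin \cite{Lin} showed that in stationary ergodic media such equations homogenize to a deterministic equation
\begin{equation}\label{limit}
\ub_t-\Fb(D^2\ub)=0,\qquad \ub(\cdot,0)=g,
\end{equation}
and obtained a rate under a mixing hypothesis. Under a finite range of dependence, Lin and Smart \cite{LS} bounded the error by a small power of $\ve$. These estimates leave open how large the random part of the error really is, and what its law is. We answer both questions.

The precise hypotheses are (F1)--(F5) below. The operator is uniformly elliptic and Lipschitz, and has no further structure. The medium is a local function of independent variables, and it contains an independent additive noise $\xi$. A typical example, at the microscopic scale, is the Isaacs equation
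\[
u_t=\inf_i\sup_j\big\{a^{ij}(x,t,\om):D^2u+f^{ij}(x,t,\om)\big\}+\xi(x,t,\om),
\]
whose coefficients $a^{ij}$, $f^{ij}$ may be random or deterministic.

The first result says that the noise removes all corners of the effective operator. It is false without noise, since $\Fb=F$ when $F$ depends on $M$ alone.

\begin{theorem}\label{thmF}
Assume (F1)--(F5). Then $\Fb$ is continuously differentiable. For all $A,K>0$ there is $C$ such that, for $|M|,|M'|\le K$,
\[
|D\Fb(M)-D\Fb(M')|\le C\log^{-A}\big(2+|M-M'|^{-1}\big).
\]
\end{theorem}

Our main result is a central limit theorem. The number $I$ in it is the Fisher information of the noise.

\begin{theorem}\label{thmCLT}
Assume (F1)--(F5). There is a continuous function $\sigma:\mathbb S^d\to[I^{-1/2},\infty)$ with the following property. Let $\ub$ solve \eqref{limit}, with $D^2\ub$ bounded and uniformly H\"older continuous in $\RR^d\times[0,T]$. Let $u^\ve$ be the solution of \eqref{hom} for which $u^\ve-\ub$ is bounded.
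\begin{enumerate}
\item[(i)] For every $p<\infty$, uniformly in $(x,t)$ and $\ve\le1/2$,
\[
\|u^\ve(x,t)-\EE u^\ve(x,t)\|_{L^p(\Omega)}\le C_p
\begin{cases}\ve^{3/2},&d=1,\\ \ve^2|\log\ve|^{1/2},&d=2,\\ \ve^2,&d\ge3.\end{cases}
\]
\item[(ii)] As $\ve\to0$, the field $Z^\ve=\ve^{-(d+2)/2}(u^\ve-\EE u^\ve)$ converges in law to the solution of
\begin{equation}\label{spde}
Z_t=D\Fb(D^2\ub):D^2Z+\sigma(D^2\ub)\,\dot W,\qquad Z(\cdot,0)=0,
\end{equation}
where $\dot W$ is space-time white noise. The convergence holds in $H^{-s}_{\rm loc}(\RR^d)$ for every $s>d/2$, jointly at any finite set of times. If $d=1$, it also holds jointly at any finite set of points $(x,t)$.
\end{enumerate}
\end{theorem}

Since $\sigma>0$, the exponent $(d+2)/2$ is sharp. The hypothesis on $\ub$ holds for every $F$ when $g$ is a quadratic polynomial, and then \eqref{spde} is the Edwards--Wilkinson equation. Suppose more generally that $D^2g$ is bounded and H\"older continuous. Then the hypothesis holds for all $T$ if $F$ is convex or concave, by the Evans--Krylov theorem. For arbitrary $F$ it holds for small $T$, by Theorem \ref{thmF} and the small perturbation theorem \cite{Sav,YW}. We do not treat lateral boundaries or the deterministic error $\EE u^\ve-\ub$, and we do not claim that the modulus in Theorem \ref{thmF} is optimal.

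\medskip
\noindent\textbf{Linearization Strategy.}
Resampling one cell of the medium changes the solution by a function $v$ which, at distance $r$, should have size $r^{-d}$. This is far below the homogenization error, so we must homogenize the equation for the difference $v$ itself. For smooth $F$ and classical solutions, its coefficients would be $DF(D^2u)$. Here neither $DF$ nor $D^2u$ need exist (see \cite{NV}). The response of a solution $u$ to a perturbation of size $\mu$ may change completely when $u$ changes by $\mu$, so it need not be an approximately local function of the medium.

We show instead that the \emph{law} of the response is stable. A feedback shift of the noise brings two nearby solutions exponentially close, at a small cost in total variation. This gives a law of large numbers for observables with exponentially large Lipschitz constants. Applied to a penalized obstacle problem, it shows that perturbations of size $\mu$ homogenize already at a scale which is a power of $|\log\mu|$. A renormalization argument then improves the relative error to $|\log\mu|^{-A}$ for every $A$. Theorem \ref{thmF} follows.

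\medskip
\noindent\textbf{Fluctuation Strategy.}
These errors are summable over dyadic scales. Hence the influence of one cell is, to leading order, a random charge times the fundamental solution of the linearized effective equation. The martingale decomposition of $u^\ve$ is therefore close to a weighted sum of stationary martingale differences, to which a classical central limit theorem applies.

\medskip
\noindent\textbf{General Assumptions.}
We write $z=(x,t)$. The medium is $\om=(\om_k)_{k\in\ZZ^{d+1}}$ with $\om_k=(\xi_k,\om_k')$, and $(\tau_k\om)_j=\om_{j+k}$. The operator is
\[
F(M,z,\om)=F_0(M,z,\om')+\sum_{k\in\ZZ^{d+1}}\xi_k\,\chi(z-k).
\]
\begin{enumerate}
\item[(F1)] \emph{Independence.} The $\om_k$ are independent and identically distributed, and $\xi_k$ is independent of $\om_k'$, which takes values in a standard Borel space.
\item[(F2)] \emph{Stationarity and locality.} $F_0$ is measurable, $F_0(M,z+k,\om')=F_0(M,z,\tau_k\om')$, and $F_0(M,z,\om')$ depends only on the $\om_k'$ with $|k-z|_\infty<1$.
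\item[(F3)] \emph{Uniform ellipticity.} With $\MM^\pm$ the Pucci operators for constants $0<\lambda\le\Lambda$,
\[
\MM^-(N)\le F_0(M+N,z,\om')-F_0(M,z,\om')\le\MM^+(N).
\]
\item[(F4)] \emph{Boundedness and regularity.} $|F_0(0,z,\om')|\le K_0$, and
\[
|F_0(M,z,\om')-F_0(M,z',\om')|\le K_0(1+|M|)|z-z'|.
\]
\item[(F5)] \emph{Noise.} The function $\chi\ge0$ is Lipschitz and supported in $[-1,1]^{d+1}$, and $\sum_k\chi(\cdot-k)\equiv1$. The variable $\xi_0$ has a compactly supported density $\mathsf p$ with $\sqrt{\mathsf p}\in H^1(\RR)$. We set $I=\int(\mathsf p')^2/\mathsf p$.
\end{enumerate}

\medskip
\noindent\textbf{Historical/Literature Review.}
Stochastic homogenization of fully nonlinear equations began with Caffarelli, Souganidis and Wang \cite{CSW}. Rates are due to Caffarelli and Souganidis \cite{CS} and Armstrong and Smart \cite{AS} in the elliptic case, and to \cite{Lin,LS} in the parabolic case. Optimal estimates for linear nondivergence equations were obtained by Armstrong and Lin \cite{AL} and Guo and Tran \cite{GT}.

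For linear equations in divergence form, fluctuations are well understood \cite{GM,DGO,AKM}. For nonlinear equations in divergence form, linearization and optimal rates were developed by Armstrong, Ferguson and Kuusi \cite{AFK} and Fischer and Neukamm \cite{FN}, in both cases by differentiating a smooth nonlinearity. Equation \eqref{spde} also describes the equilibrium fluctuations of reversible gradient interface models \cite{GOS}.

Several of our tools adapt known ones. The feedback shift is an asymptotic coupling in the sense of \cite{Hai,HM}, with a control of the type used in \cite{AOT}. Section \ref{secqual} uses a penalized form of the subadditive contact measure of \cite{CSW}, and a choice of scales in the spirit of \cite{CS}. Lemma \ref{glue} is a form of the perturbed test function method \cite{Ev}. Lemma \ref{flat} follows the iterations of \cite{AvL,Sav}. Section \ref{secrate} is a perturbative renormalization, as in \cite{BK,SZ}.

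\medskip
\noindent\textbf{Outline of the Paper.}
Section \ref{secpre} collects the results we quote and constructs stationary solutions. Section \ref{secLLN} contains the coupling and the law of large numbers. Differences of solutions are homogenized qualitatively in Section \ref{secqual}, and with a rate in Section \ref{secrate}, where Theorem \ref{thmF} is proved. Section \ref{secinf} describes the influence of one cell. Theorem \ref{thmCLT} is proved in Section \ref{secCLT}.

\section{Preliminaries}\label{secpre}
\subsection{Notation}
Let $Q_R(z)=B_R(x)\times(t-R^2,t]$ and $Q_R=Q_R(0)$, and let $d(z,z')$ be the parabolic distance. Let $\mathbb A$ be the set of symmetric matrices with eigenvalues in $[\lambda,\Lambda]$. Thus $\MM^+(N)=\max_{a\in\mathbb A}a:N$ and $\MM^-(N)=\min_{a\in\mathbb A}a:N$. Fix $C_0$ with $|\MM^\pm(N)|\le C_0|N|$.

We work at the microscopic scale. A \emph{solution} is a viscosity solution of
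\begin{equation}\label{eq}
u_t=F(D^2u,z,\om).
\end{equation}
An affine function $\ell$ always depends on $x$ only, so adding one preserves solutions. We set
\[
[f]_V=\inf_\ell\sup_V|f-\ell|,\qquad P_M(x,t)=\tfrac12x\cdot Mx+t\Fb(M).
\]
We say that $f$ is \emph{$\delta$-close} to $f'$ on $Q_R(z)$ if $[f-f']_{Q_R(z)}\le\delta R^2$.

Let $\FF_n=\sigma(\om_k:k_{d+1}\le n)$. A random solution is \emph{adapted} if, for each integer $n$, its restriction to $\{t\le n\}$ is $\FF_n$-measurable modulo affine functions.

Matrices called $M$ satisfy $|M|\le K$, where $K$ is arbitrary and is enlarged by a bounded amount when needed. Constants $C,c>0$ depend on $K$ and on the data in (F1)--(F5). The exponent $\al\in(0,1/2]$ depends on $d,\lambda,\Lambda$ and, from Section \ref{secinf} on, on the H\"older exponent of $D^2\ub$. These may change from line to line.

A statement involving a scale $R$ holds \emph{with overwhelming probability} (w.o.p.) if it holds outside an event of probability at most $C_pR^{-p}$ for every $p$. The constants $C_p$ must be uniform in the location, the matrices, the amplitudes and the adapted solutions involved. This property survives the intersection of polynomially many events.

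\subsection{Parabolic Regularity}
We write $\LL y=f$ if $y_t-\MM^+(D^2y)\le f\le y_t-\MM^-(D^2y)$ in the viscosity sense. We write $|\LL y|\le b$ if the first inequality holds with $f=b$ and the second with $f=-b$. By (F3) and (F4), equation \eqref{eq} with a continuous source has a comparison principle \cite{IL,Lin}. Hence, if $u$ and $u'$ solve it with sources $f$ and $f'$, then $\LL(u-u')=f-f'$.

We use the following standard estimates \cite{W}.
\begin{itemize}
\item (ABP) If $\LL y=f$ in $Q_R$ and $y=0$ on $\partial_pQ_R$, then $|y|\le CR^2(\fint_{Q_R}|f|^{d+1})^{1/(d+1)}$.
\item (Krylov--Safonov) If $|\LL y|\le b$ and $|y|\le bR^2$ in $Q_R$, then $|y(z)-y(z')|\le CbR^2(d(z,z')/R)^\al$ in $Q_{R/2}$. This holds up to the boundary if the boundary values obey such an estimate.
\item (Local maximum principle) If $\LL y=0$ in $Q_R$, then $\sup_{Q_{R/2}}y^2\le C\fint_{Q_R}y^2$.
\end{itemize}

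We need three barriers. Write $\langle x\rangle=(1+|x|^2)^{1/2}$. First, the functions
\begin{equation}\label{expbar}
\exp\big(Ct/r^2+j\langle x/r\rangle\big),\qquad|j|\le2,
\end{equation}
satisfy $y_t\ge\MM^+(D^2y)$. In particular, comparison holds in the whole space for functions of quadratic growth. Second, as in \cite{Lin}, the function $b_R=c(1-|x|^2/R^2)(t+R^2)$ vanishes on $\partial_pQ_R$ and satisfies $\partial_tb_R-\MM^-(D^2b_R)\le1$. Third, comparison with $\exp(c\langle x/R\rangle-ct/R^2)$ shows that
\begin{equation}\label{mass}
|\LL y+R^{-2}y|\le R^{-2}b\ \text{ in }Q_{jR}\quad\Longrightarrow\quad\sup_{Q_R}|y|\le b+Ce^{-cj}\sup_{Q_{jR}}|y|.
\end{equation}

We use Wang's $W^{2,\epsilon}$ estimate \cite{W} (see \cite[Proposition 3.1]{Dan}) in the following form.

\smallskip
\noindent(W) \emph{Let $|\LL y|\le\delta$ in $Q_R$, $[y]_{Q_R}\le\delta R^2$ and $1\le L\le\delta R$. Then $[y]_{Q_L(k)}\le C\delta^{1/2}L^2$ for all but a fraction $C\delta^\al$ of the lattice points $k\in Q_R$.}
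\smallskip

\noindent To obtain this form, apply the estimate on cylinders of radius $\delta^{1/8}R$ which cover $Q_R$ up to a boundary layer. Off a set of relative measure $C\delta^\al$, the function $y$ is touched from above and below, for earlier times, by paraboloids of opening $\delta^{1/2}$. One such point in $k+[0,1)^{d+1}$ suffices.

Finally, let $\ab$ be an $\mathbb A$-valued field with modulus of continuity $C\log^{-A}(2+1/s)$, where $A\ge2$. If $h_t=\ab:D^2h$ and $|h|\le1$ in $Q_1$, then $D^2h$ is bounded in $Q_{1/2}$, with modulus $C\log^{1-A}(2+1/s)$ \cite{XW}. This equation has a fundamental solution which is continuous off the diagonal and obeys the Gaussian upper bound on bounded time intervals \cite{DKL}.

The next lemma passes from local to global approximation.

\begin{lemma}\label{glue}
Let $V=B_R(x_0)\times(t_0,t_1]$ and $V_\rho=\{z\in V:Q_\rho(z)\subset V\}$. Let $u,\psi\in C(\overline V)$, with $u$ a solution. Suppose that for each $z\in V_\rho$ some solution is $\delta$-close to $\psi$ on $Q_\rho(z)$. Let $\beta$ be smooth, with $\beta_t\ge\MM^+(D^2\beta)$ and $|u-\psi|\le\beta$ on $\overline V\setminus V_\rho$. Then $|u-\psi|\le\beta+C\delta(t-t_0)$ in $V$.
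\end{lemma}

\begin{proof}
Suppose that $u-\psi-\beta-C'\delta(t-t_0)$ has a positive maximum. It is attained in $V_\rho$, say at the origin. Take a solution $u'$ with $|u'-\psi|\le\delta\rho^2$ in $Q_\rho$, and let $y=u-u'-\beta$. Then $y-C'\delta t\le y(0)+2\delta\rho^2$ in $Q_\rho$. The function $y-C'\delta t+C'\delta b_\rho$ is a subsolution of $\partial_t-\MM^+$. The maximum principle gives $C'b_\rho(0)\le2\rho^2$, which is false for large $C'$. The lower bound is symmetric.
\end{proof}

\subsection{Stationary Solutions}
We quote one result from homogenization theory. By \cite[Theorem 1.1]{LS} with quadratic data, w.o.p. the solution in $Q_R(z)$ with boundary values $P_M$ is within $R^{2-\al}$ of $P_M$. (That theorem uses only $\ZZ^{d+1}$-stationarity, and a rescaling makes the range of dependence one.) Taking a net in $M$, we find that w.o.p. $Q_R(z)$ is \emph{good}, which means that
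\begin{equation}\label{good}
\text{for every $|M|\le K$ there is a solution $P_M+w_M$ in $Q_R(z)$ with $|w_M|\le R^{2-\al}$.}
\end{equation}
The operator $\Fb$ satisfies (F3).

Let $\vp^R$ be the bounded solution of
\[
R^{-2}\vp+\vp_t=F(M+D^2\vp,z,\om)-\Fb(M)\qquad\text{in }\RR^{d+1}.
\]
It is stationary and adapted, and $|\vp^R|\le CR^2$. By \eqref{mass}, changing the equation outside $Q_{jR}(z)$ changes $\vp^R$ by at most $CR^2e^{-cj}$ in $Q_R(z)$. Applying \eqref{mass} to $\vp^R-w_M$ on a good cylinder of radius $R\log^2R$ gives
\begin{equation}\label{phi}
|\vp^R|\le R^{2-\al}\quad\text{in $Q_R(z)$, w.o.p.}
\end{equation}

\begin{lemma}\label{stat}
For every $M$ there is an adapted solution $U_M$ in $\RR^{d+1}$, defined and stationary modulo affine functions, such that for $L\ge1$
\begin{align}
\PP\big[[U_M-P_M]_{Q_L(z)}>L^{2-\al}\big]&\le CL^{-\al},\label{Uclose}\\
\PP\big[[U_M-U_{M'}]_{Q_L(z)}>C|M-M'|^{1/2}L^2\big]&\le C|M-M'|^{\al}.\label{Ucont}
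\end{align}
\end{lemma}

\begin{proof}
Let $y=\vp^R-\vp^{2R}$. By \eqref{phi}, w.o.p. $|y|\le CR^{2-\al}$ and $|\LL y|\le CR^{-\al}$ in $Q_R$. For $L\le R^{1-\al/4}$ we apply (W) with $\delta=CR^{-\al/4}$ and use stationarity. For larger $L$ we use the bound on $|y|$. After decreasing $\al$, this gives
\[
\PP\big[[y]_{Q_L(z)}>R^{-\al}L^2\big]\le CR^{-\al}\qquad(1\le L\le R).
\]
By the Borel--Cantelli lemma, $P_M+\vp^R$ converges along dyadic $R$, locally uniformly modulo affine functions. The limit $U_M$ is a solution by \eqref{phi}. Summing over dyadic $R\ge L$ gives \eqref{Uclose}. For \eqref{Ucont}, apply (W) to $U_M-U_{M'}$ on $Q_R$, use stationarity, and let $R\to\infty$.
\end{proof}

\section{A Law of Large Numbers}\label{secLLN}

\begin{definition}
Let $r\ge2$ be an integer. An \emph{$r$-observable} is a measurable function $\Phi(u,\om)\in[-1,1]$ of a solution $u$ in $Q_r$ and of the variables $\om_j$ which enter the equation there. It is defined for all real values of the $\xi_j$. Whenever $\om'=\tilde\om'$, it satisfies
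\[
|\Phi(u,\om)-\Phi(\tilde u,\tilde\om)|\le e^r\big([u-\tilde u]_{Q_r}+\max_j|\xi_j-\tilde\xi_j|\big).
\]
We write $\Phi_k(u)=\Phi(u(\cdot+k),\tau_k\om)$.
\end{definition}

An $r$-observable is also an $r'$-observable for every $r'\ge r$.

\subsection{The Coupling}
Let $\mathcal C=B_{r^3}\times(-2r^2,0]$. For $f\in C(\overline B_{r^3})$, let $u^f$ be the solution in $\mathcal C$ which equals $f(x)$ on $\partial_p\mathcal C$. Define
\[
\widehat\Phi(f)=\EE\big[\Phi(u^f,\om)\mid\FF_{-2r^2}\big].
\]
This averaging replaces the exponential Lipschitz constant by a polynomial one.

\begin{lemma}\label{couple}
For every $r$-observable $\Phi$ with $r$ large, $|\widehat\Phi(f)-\widehat\Phi(f')|\le Cr^{3d+2}[f-f']_{B_{r^3}}$.
\end{lemma}

\begin{proof}
Assume that $|f-f'|\le\delta$. Let $L$ be a large constant and $e=(0,\dots,0,1)$. Call a site $k$ \emph{controlled} if $k\in\mathcal C$ and $d(k,\partial_p\mathcal C)\ge2L$. Let $\tilde u$ be the solution with data $f'$ in the medium where $\xi_k$ is replaced by $\xi_k+\Delta_k$. Here
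\[
\Delta_k=-L^{-2}y(k-e)\ \text{ at controlled sites},\qquad\Delta_k=0\ \text{ elsewhere},\qquad y=\tilde u-u^f.
\]
Since $\chi(\cdot-k)$ vanishes up to time $k_{d+1}-1$, this defines $\tilde u$ one time layer after another. The shift $\Delta_k$ depends only on earlier layers of $\om$, and $\LL y=\sum_k\Delta_k\chi(\cdot-k)$.

If $\chi(z-k)\ne0$ and $k$ is controlled, then $k-e\in Q_{L/2}(z)$ and $Q_L(z)\subset\mathcal C$. The Krylov--Safonov estimate gives
\begin{equation}\label{delay}
|y(k-e)-y(z)|\le CL^{-\al}\sup_{Q_{2L}(z)\cap\mathcal C}|y|.
\end{equation}
Let $Y=\sup_{\mathcal C}|y|$. For large $L$, \eqref{delay} shows that the source is nonpositive where $y>Y/2$ and nonnegative where $y<-Y/2$. By the maximum principle $Y\le\max(Y/2,\delta)$. Hence $Y\le\delta$ and $|\Delta_k|\le\delta$.

Next, suppose that all sites which enter the equation in $Q_{(j+2)L}(z)$ are controlled, and that $|y|\le Y'$ there. Since $\sum_k\chi(\cdot-k)=1$, \eqref{delay} gives $|\LL y+L^{-2}y|\le CL^{-2-\al}Y'$ in $Q_{jL}(z)$. By \eqref{mass},
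\[
|y(z)|\le C(L^{-\al}+e^{-cj})Y'\le Y'/2,
\]
once $j$ and $L$ are fixed large enough. Near $Q_r$ this can be iterated $cr^2$ times. So $y$ and the shifts are at most $\delta e^{-cr^2}$ there, and
\[
|\Phi(\tilde u,\xi+\Delta,\om')-\Phi(u^f,\xi,\om')|\le2\delta e^{r-cr^2}\le C\delta.
\]

Finally, condition on $\om'$ and $\FF_{-2r^2}$. Given the earlier layers, the law of $\xi_k+\Delta_k$ is within $\delta\|\mathsf p'\|_{L^1}\le\delta\sqrt I$ of the law of $\xi_k$ in total variation. Coupling the controlled sites one at a time, we see that the law of $\xi+\Delta$ is within $Cr^{3d+2}\delta$ of the law of $\xi$. Since $\tilde u$ is $u^{f'}$ evaluated at the noise $\xi+\Delta$, the conditional expectation of $\Phi(\tilde u,\xi+\Delta,\om')$ is within $Cr^{3d+2}\delta$ of $\widehat\Phi(f')$.
\end{proof}

\subsection{Averages Along Adapted Solutions}
\begin{proposition}\label{LLN}
There is $m=m(d,\lambda,\Lambda)\ge6$ with the following property. Let $\Phi$ be an $r$-observable, $R\ge r^m$, and $u$ an adapted solution in $Q_R(z)$. Let $\theta_k\in[0,1]$ be deterministic weights, indexed by the lattice points with $Q_r(k)\subset Q_R(z)$. Then w.o.p. in $R$, if $u$ is $r^{-m}$-close to $P_M$ on $Q_R(z)$,
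\[
\Big|\sum_k\theta_k\big(\Phi_k(u)-\EE\Phi(U_M)\big)\Big|\le\frac Cr|Q_R|.
\]
\end{proposition}

\begin{proof}
We may assume that $r$ is large and discard the $k$ with $Q_{r^3}(k)\not\subset Q_R(z)$. Let $f_k$ be the restriction of $u(\cdot+k)$ to the bottom of $\mathcal C$. Let $\vp=\vp^{\sqrt R}$, and let $f_k^*$ be the corresponding restriction of $P_M+\vp$. A subscript $k$ on a functional means that it is evaluated in the medium $\tau_k\om$. We make four replacements. Each costs at most $C|Q_R|/r$, w.o.p.

\emph{Step 1.} Let $\delta=Cr^{-\al m/2}$. By \eqref{phi}, we may apply (W) with this $\delta$ to $u-P_M-\vp$ and to $c\delta u$. For $m$ large, all but a fraction $C/r$ of the $k$ satisfy
\begin{equation}\label{most}
[u-P_M-\vp]_{Q_{r^3}(k)}\le Cr^{-3d-3},\qquad[u]_{Q_{r^3}(k)}\le Cr^{m}.
\end{equation}
For such $k$, the barrier \eqref{expbar} shows that $u(\cdot+k)$ and $u^{f_k}$ differ by at most $Cr^me^{-r^2}$ in $Q_r$. So we may replace $\Phi_k(u)$ by $\Phi(u^{f_k},\tau_k\om)$.

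\emph{Step 2.} Fix the spatial part of $k$ and the residue of $k_{d+1}$ modulo $2r^2$. Since $u$ is adapted, the variables $\Phi(u^{f_k},\tau_k\om)-\widehat\Phi_k(f_k)$ are then bounded martingale differences. By Azuma's inequality and a union bound, we may replace $\Phi(u^{f_k},\tau_k\om)$ by $\widehat\Phi_k(f_k)$.

\emph{Step 3.} By Lemma \ref{couple} and \eqref{most}, we may replace $\widehat\Phi_k(f_k)$ by $\widehat\Phi_k(f_k^*)$.

\emph{Step 4.} The field $\widehat\Phi_k(f_k^*)$ is stationary. By Lemma \ref{couple} and the locality of $\vp$, it is within $C\exp(-cR^{1/8})$ of a function of the variables which enter the equation in $Q_{R^{5/8}}(k)$. Hoeffding's inequality along the time direction lets us replace it by its mean.

This proves the estimate with $\EE\Phi(U_M)$ replaced by a constant which does not depend on $u$ or $\theta$. By \eqref{Uclose}, the same argument applies to $U_M$ outside an event of probability $C/r$, with $\delta=Cr^{-\al m/2}$ as before. Taking $\theta\equiv1$ and expectations shows that the constant is $\EE\Phi(U_M)+O(1/r)$.
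\end{proof}

\section{The Homogenization of Differences}\label{secqual}
\subsection{The Cell Problem Around a Solution}
Fix an amplitude $0<\mu\le1/2$ and a matrix $N$ with $|N|\le\mu$. For $|q|\le C_0+2$ let $P=\frac12x\cdot Nx+\mu qt$. Given a solution $u$ in a cylinder $Q$, define $y=y_Q[u,q]$ by requiring that
\[
u+P+\mu y\ \text{ is a solution in }Q,\qquad y=0\text{ on }\partial_pQ.
\]
Then $|\LL y|\le C$, so $|y|\le CR^2$ on a cylinder of radius $R$. By comparison, for $s\ge0$,
\begin{equation}\label{mono}
s\,b_R\le y_{Q_R}[u,q-s]-y_{Q_R}[u,q]\le CsR^2.
\end{equation}
Let $\qb=\qb(M)=(\Fb(M+N)-\Fb(M))/\mu$. Comparison with $P_{M+N}+w_{M+N}$ and \eqref{Uclose} show that, for fixed $\mu$,
\begin{equation}\label{ident}
R^{-2}\sup_{Q_R}|y_{Q_R}[U_M,\qb]|\to0\quad\text{in probability as }R\to\infty.
\end{equation}
We need a version of \eqref{ident} at scales far below $1/\mu$.

\begin{definition}
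The triple $(\mu,r,\eta)$ is \emph{admissible} if the following holds for all $|M|\le K$, $|N|\le\mu$, $R\ge r$ and all adapted solutions $u$ in $Q_R(z)$. W.o.p. in $R$, if $u$ is $r^{-1}$-close to $P_M$ on $Q_R(z)$, then $|y_{Q_R(z)}[u,\qb]|\le\eta R^2$.
\end{definition}

Define the penalized function $y^+=y_Q^+[u,q]$ by requiring that $y^+=0$ on $\partial_pQ$ and that $u^+=u+P+\mu y^+$ solves
\[
u^+_t=F(D^2u^+,z,\om)+C_1\mu(1-y^+)_+.
\]
For $C_1=2C_0+2$, the function $u+P$ is a subsolution. So $y^+\ge0$, and also $y^+\ge y$. By comparison, $y_Q^+$ increases with $Q$. Set
\[
\Phi^+_Q=\fint_Q(1-y^+_Q)_+\in[0,1].
\]
The ABP estimate for $y^+-y$ gives
\begin{equation}\label{abp}
y_{Q_R}\ge-CR^2(\Phi^+_{Q_R})^{1/(d+1)}.
\end{equation}
Monotonicity in $Q$ gives $\fint_{Q_r(k)}(1-y^+_{Q_R})_+\le\Phi^+_{Q_r(k)}$. Averaging over the $k$ with $Q_r(k)\subset Q_R$, we get for $R\ge r^2$
\begin{equation}\label{sub}
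\Phi^+_{Q_R}\le\frac1{|Q_R|}\sum_k\Phi^+_{Q_r(k)}+\frac Cr.
\end{equation}
If $y^+_{Q_R}\ge1$ on a subcylinder, the terms with $Q_r(k)$ inside it may be omitted.

By comparison, $\Phi^+_{Q_r}$ is an $r$-observable as soon as $Cr^2/\mu\le e^r$. We assume this of all scales in this subsection. Penalizing from the other side gives the symmetric statements. Set
\[
\eta_\pm(r,q)=r^{-2}\,\EE\sup_{Q_r}\big(y_{Q_r}[U_M,q]\big)_\pm.
\]
The next lemma transfers a bound in expectation, at one scale and for one solution, to all larger scales and all adapted solutions.

\begin{lemma}\label{transfer}
Let $|q|\le C_0+1$, $R\ge r^m$, and let $u$ be adapted. W.o.p., if $u$ is $r^{-m}$-close to $P_M$ on $Q_R(z)$, then
\[
\sup\big(y_{Q_R(z)}[u,q]\big)_\pm\le C\big(\eta_\pm(r,q)+1/r\big)^\al R^2.
\]
Moreover, $\pm(\qb-q)\le C(\eta_\pm(r,q)+1/r)^\al$.
\end{lemma}

\begin{proof}
We treat the lower sign. Let $\theta^6=\eta_-(r,q)+1/r$ and $s=\theta^3$. We may assume that $\theta\le1$. Outside a subset of $Q_r$ of relative measure $C\theta$ we have $b_r\ge c\theta^2r^2$. There, by \eqref{mono},
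\[
y^+_{Q_r}[U_M,q-s]\ge c\theta^5r^2-\sup\big(y_{Q_r}[U_M,q]\big)_-.
\]
By Markov's inequality, the right side is at least $1$ with probability $1-C\theta$. Hence $\EE\Phi^+_{Q_r}[U_M,q-s]\le C\theta$. Proposition \ref{LLN} and \eqref{sub} give $\Phi^+_{Q_R(z)}[u,q-s]\le C\theta$ w.o.p. The first claim now follows from \eqref{abp} and \eqref{mono}. For the second, take $u=U_M$, let $R\to\infty$, and use \eqref{ident} and \eqref{mono}.
\end{proof}

Write $L_\mu=2+|\log\mu|$.

\begin{proposition}\label{qual}
For every $\eta>0$ there is $n_\eta$ such that $(\mu,L_\mu^{n_\eta},\eta)$ is admissible for all $0<\mu\le1/2$.
\end{proposition}

\begin{proof}
We prove the lower bound on $y$; the upper bound is symmetric. Fix a small $s>0$ and let $q=\qb-s$. We will choose $\theta$ small, and then $J$ and $n_0$ large, all in terms of $s$. Let $r_0=\lceil L_\mu^{n_0}\rceil$ and $r_{j+1}=r_j^{m'}$, where $m'\ge m/\al$ is a fixed integer. Put $\pi_j=\EE\Phi^+_{Q_{r_j}}[U_M,q]$. We claim that $\pi_j\le s^{d+1}$ for some $j\le J$.

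Let $r=r_j$ and $R=r_{j+1}$. Fix $C\theta^{-d-2}$ cylinders of radius $\theta R$ in $Q_R$, such that each point of $Q_R$ is within $C\theta R$ of one of them. Let $H_j$ be the event that $y^+_{Q_R}[U_M,q]\ge1$ on one of these cylinders.

Off $H_j$, the H\"older estimate gives $y\le y^+\le1+C\theta^\al R^2$. If $\PP[H_j]\le\theta$, then $\eta_+(R,q)\le C\theta^\al$. The last statement of Lemma \ref{transfer} would then give $s\le C\theta^\al$, with a smaller $\al$. We choose $\theta$ so that this is false. Thus $\PP[H_j]>\theta$.

Now use \eqref{sub}, omitting on $H_j$ the terms inside the cylinder where $y^+\ge1$. Apply Proposition \ref{LLN} to the finitely many resulting choices of weights. By \eqref{Uclose}, its hypothesis fails for $U_M$ with probability at most $C/r$. Taking expectations,
\[
\pi_{j+1}\le\pi_j-c\theta^{d+3}\pi_j+C(\theta)/r_j.
\]
For large $J$ and $n_0$, this is incompatible with $\pi_j>s^{d+1}$ for all $j\le J$. The claim follows.

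For this $j$, \eqref{abp} and \eqref{mono} give $\eta_-(r_j,\qb)\le Cs$. By Lemma \ref{transfer}, w.o.p. $y\ge-Cs^\al R^2$ whenever $R\ge r_J^m$ and $u$ is $r_J^{-m}$-close to $P_M$. Since $r_J^m$ is bounded by a power of $L_\mu$, the proof is complete.
\end{proof}

\subsection{Consequences for $\Fb$ and for Solutions}
\begin{corollary}\label{AL}
Suppose that $(\mu,r,\eta)$ is admissible and $\mu\le\eta/r$. Then for every $M$ there is $\ab_\mu(M)\in\mathbb A$ such that
\[
|\Fb(M+X)-\Fb(M)-\ab_\mu(M):X|\le C\eta|X|+C\mu\qquad\text{for }|X|\le c/r.
\]
\end{corollary}

\begin{proof}
Let $|M'-M|\le c'/r$. With probability tending to one as $R\to\infty$, $U_{M'}$ is $r^{-1}$-close to $P_M$ on $Q_R$, and then $|y_{Q_R}[U_{M'},\qb(M)]|\le\eta R^2$. By \eqref{ident} for $M'$ and \eqref{mono},
\[
|\qb(M')-\qb(M)|\le C\eta\qquad\text{for every }|N|\le\mu.
\]
Let $(E_i)$ be an orthonormal basis of $\mathbb S^d$, and define $\ab_\mu$ by $\mu\,\ab_\mu:E_i=\Fb(M+\mu E_i)-\Fb(M)$. Join $M$ to a point within $C\mu$ of $M+X$ by at most $C|X|/\mu$ steps $\pm\mu E_i$. Each step changes $\Fb$ by $\pm\mu\,\ab_\mu:E_i+O(\eta\mu)$, which gives the estimate. Testing it with $X\ge0$ of rank one and norm $c/r$ shows that $\ab_\mu$ is within $C\eta$ of $\mathbb A$. We replace $\ab_\mu$ by its projection onto $\mathbb A$.
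\end{proof}

\begin{lemma}\label{flat}
There is $\delta_0>0$ such that the following holds w.o.p. in $r$. If $R\ge r$, $\delta\le\delta_0$, and a solution $u$ is $\delta$-close to some $P_M$ on $Q_R(z)$, then $u$ is $C(\delta+r^{-\al})$-close to $P_M$ on $Q_r(z)$. In particular, w.o.p. $U_M$ is $r^{-\al}$-close to $P_M$ on $Q_r(z)$.
\end{lemma}

\begin{proof}
Take $z=0$. W.o.p. the cylinders $Q_\rho$ with $\rho\ge r$ are all good. Suppose that $|u-P_{M'}|\le E\rho^2$ in $Q_\rho$, after subtracting an affine function, and that $E'=E+\rho^{-\al}$ is small. Then $y=u-P_{M'}-w_{M'}$ satisfies $\LL y=0$ and $|y|\le E'\rho^2$.

Fix small numbers $\theta$, $\theta'\le\theta$ and $\eta$. Apply Proposition \ref{qual} and Corollary \ref{AL} with $\mu=\eta E'$. If $E'$ is small enough, we obtain $a\in\mathbb A$ with
\[
|\Fb(M'+X)-\Fb(M')-a:X|\le C\eta(|X|+E')\qquad\text{for }|X|\le C\theta^{-2}E'.
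\]
Let $h$ solve $h_t=a:D^2h$ in $Q_{\rho/2}$, with $h=y$ on the parabolic boundary. We apply Lemma \ref{glue} in $V=Q_{(1/2-\theta)\rho}$, with $\psi=P_{M'}+h$ and radius $\theta'\rho$. The local solution at $z'$ is $P_{M'+X}+w_{M'+X}$, where $X=D^2h(z')$. In the boundary layer, the H\"older estimates give $|y-h|\le C\theta^\al E'\rho^2$. With the interior estimates for $h$, we obtain
\[
|u-\psi|\le C(\theta^\al+\theta^{-3}\theta'+\theta^{-2}\eta)E'\rho^2+C(\theta')^{-2}\rho^{2-\al}\qquad\text{in }V.
\]
Let $M''=M'+D^2h(0)$, so that $|M''-M'|\le CE'$. For $\varrho\le1/4$, the function $\psi$ is $C(\varrho+\eta)E'$-close to $P_{M''}$ on $Q_{\varrho\rho}$. Choose $\varrho$, then $\theta$, and then $\theta'$ and $\eta$. We conclude that $u$ is $(E/2+C\rho^{-\al})$-close to $P_{M''}$ on $Q_{\varrho\rho}$.

Iterate along $\rho_j=\varrho^jR\ge r$. Then $E_j\le2^{-j}\delta+C\rho_j^{-\al}$. The matrix moves by at most $C\sum_jE_j'\le C(\delta+r^{-\al})$ in total, so the iteration can be continued. This proves the first claim. The second follows by letting $R\to\infty$ and using \eqref{Uclose}.
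\end{proof}

\section{A Rate for Differences and the Proof of Theorem \ref{thmF}}\label{secrate}
\subsection{Comparison With a Linear Equation}
Fix a large $r$ and times $t_0<t_1\le t_0+3r^2$. Let $\ab$ be an $\mathbb A$-valued field which satisfies, for some $A\ge2$,
\begin{equation}\label{amod}
|\ab(z)-\ab(z')|\le C\log^{-A}\big(2+r/d(z,z')\big).
\end{equation}
Let $\Sb_{s,t}$ be the solution operator of $h_t=\ab:D^2h$. We call a solution $u$ \emph{$(\eta,\mu_-,\mu_+)$-linear} on a set $V$ if, for all $z\in V$ and $|N|\le\mu_+$, some solution is $\eta(|N|+\mu_-)$-close to
\[
u+\tfrac12x\cdot Nx+t\,\ab(z):N\qquad\text{on }Q_{\sqrt r}(z).
\]

\begin{lemma}\label{step}
Let $u$ be $(\eta,\mu_-,\mu_+)$-linear on $B_{r\log r}(x_0)\times[t_0,t_1]$. Let $u'$ be any solution, and let $v=u'-u$. Suppose that $|v|\le Ze^{|x-x_0|/r}$ in $\RR^d\times[t_0-r^2/2,t_1]$, where $\mu_-\le Z/r^2\le\mu_+/r$. Then
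\[
|v(\cdot,t)-\Sb_{t_0,t}v(\cdot,t_0)|\le CZ(\eta+\log^{1-A}r)^\al\qquad\text{in }B_r(x_0),\quad t_0\le t\le t_1.
\]
The exponent $\al$ does not depend on $A$.
\end{lemma}

\begin{proof}
Take $x_0=0$ and $h(\cdot,t)=\Sb_{t_0,t}v(\cdot,t_0)$. By \eqref{expbar}, $|h|\le CZe^{|x|/r}$. Let $\theta^5=\eta+\log^{1-A}r$, which we may assume is small. By the H\"older estimates, $|v-h|\le CZ\theta^\al e^{|x|/r}$ for $t\le t_0+2\theta^2r^2$.

Let $V=B_{r|\log\theta|}\times(t_0+\theta^2r^2,t_1]$. There $|D^2h|\le CZ\theta^{-3}r^{-2}\le\mu_+$. On each $Q_{\sqrt r}(z)\subset V$, the oscillations of $D^2h$ and $h_t$ are at most $CZ\theta^{-3}r^{-2}\log^{1-A}r$. Taking $N=D^2h(z)$, we see that some solution is $CZ\theta^2r^{-2}$-close to $u+h$ on $Q_{\sqrt r}(z)$.

The function $\beta=CZ\theta^\al\exp(C(t-t_0)/r^2+2\langle x/r\rangle)$ dominates $|v-h|$ near the bottom and the side of $V$. Lemma \ref{glue}, applied to $u'$ and $\psi=u+h$, gives the result.
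\end{proof}

\begin{remark}\label{net}
Let $u$ be adapted and $V$ deterministic. Let $\operatorname{diam}V$, $\mu_+/\mu_-$ and $1/\eta$ be bounded by powers of $r$. Suppose that, for deterministic matrices $M(z)$, $z\in V$:
\begin{enumerate}
\item[(a)] w.o.p. $u$ is $r^{-\al}$-close to $P_{M(z)}$ on $Q_{2\sqrt r}(z)$;
\item[(b)] $(\mu,r^\al,\eta)$ is admissible for every $\mu\in[\mu_-,\mu_+]$;
\item[(c)] $|\Fb(M(z)+N)-\Fb(M(z))-\ab(z'):N|\le C\eta(|N|+\mu_-)$ for $|N|\le\mu_+$ and $z'\in Q_{2\sqrt r}(z)$.
\end{enumerate}
Then w.o.p. $u$ is $(C\eta,\mu_-,\mu_+)$-linear on $V$. Indeed, we apply (b) with $\mu=\max(|N|,\mu_-)$, for $z$ in a net of unit mesh which includes the top of $V$, and for $N$ in a net of mesh $\eta\mu_-$. These are polynomially many events.
\end{remark}

\subsection{Renormalization}
\begin{proposition}\label{rate}
Let $A>0$ and $0<\vartheta\le1/4$. There is $C$ such that $(\mu,\mu^{-\vartheta},CL_\mu^{-A})$ is admissible for all $0<\mu\le1/2$.
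\end{proposition}

\begin{proof}
We may assume that $\mu$ is small. Fix $M$, $|N|\le\mu$ and an integer $r$. For $n\ge0$, let
\[
u^n=U_M+\tfrac12x\cdot Nx+\mu w^n
\]
be the solution for $t\ge nr^2$ with $w^n(\cdot,nr^2)=0$. It is adapted. Also $|\LL w^n|\le C_0$ and $|w^n|\le C_0(t-nr^2)$. The field $w^n$ is stationary in space and is a time shift of $w^0$. For such fields we write
\[
\|f\|^2=\EE\int_{[0,1]^d}f^2,\qquad\|f\|_r^2=\EE\sup_{B_r}f^2.
\]
Define
\[
\mathcal E(r)=\min_{q}\ \sup_{0\le t\le4r^2}r^{-2}\|w^0(\cdot,t)-qt\|.
\]
The minimum is attained at some $|q|\le C_0$, and $\mathcal E(r)\le C$.

We will find an integer $m_1$ and a constant $C_2$ with the following property. For every small $\eta_0$ there is $n_1$ such that
\begin{equation}\label{RG}
\mathcal E(R)\le C_2\big(\eta_0\mathcal E(r)+1/r\big)\qquad\text{whenever }r\ge L_\mu^{n_1},\quad R=r^{m_1}\le\mu^{-1/4}.
\end{equation}
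It is essential that $m_1$ and $C_2$ do not depend on $\eta_0$.

\emph{Step 1: a recursion.} Let $q$ be optimal at scale $r$, and let $n\le n_*=4R^2/r^2$. For $t\ge nr^2$ set
\[
y^n=w^0-w^n-qnr^2,\qquad d^n=y^n-y^{n-1}=w^{n-1}-w^n-qr^2.
\]
Then $\LL y^n=\LL d^n=0$, and $\|d^n(\cdot,t)\|\le2\mathcal E(r)r^2$ for $t\le(n+3)r^2$. By the local maximum principle,
\begin{equation}\label{dn}
\EE\sup\big\{|d^n(x,t)|^2:x\in B_r,\ n+\tfrac12\le t/r^2\le n+3\big\}\le C\mathcal E(r)^2r^4.
\end{equation}
Let $\eta$ be small in terms of $\eta_0$. Let $\ab=\ab_{\mu^2}(M)$ be the constant matrix given by Proposition \ref{qual} and Corollary \ref{AL} for this $\eta$, and let $\mathsf K=\exp(r^2\,\ab:D^2)$. Put $Y_n=y^{n-1}(\cdot,nr^2)$. Then $Y_1=0$ and
\begin{equation}\label{rec}
Y_{n+1}=\mathsf KY_n+e_n+f_n,
\end{equation}
where
\[
f_n=d^n(\cdot,(n+1)r^2),\qquad e_n=y^{n-1}(\cdot,(n+1)r^2)-\mathsf Ky^{n-1}(\cdot,nr^2).
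\]
Note that $e_1=0$, and that $\|f_n\|_r\le C\mathcal E(r)r^2$ by \eqref{dn}.

\emph{Step 2: the error $e_n$.} For $n\ge2$ define the random variables
\[
\Theta_n=\inf_\ell\sup_xe^{-|x|/r}|Y_n-\ell|,\qquad
Z_n=\inf_\ell\sup_{x,\ n-\frac12\le t/r^2\le n+1}e^{-|x|/r}|y^{n-1}-\ell|,
\]
and let $\Theta_1=0$. Write $y^{n-1}=y^{n-2}+d^{n-1}$. The first term evolves from $Y_{n-1}$, so we can bound it with \eqref{expbar}. For the second we use \eqref{dn} and stationarity. This gives
\[
\|Z_n\|_{L^2(\Omega)}\le C\|\Theta_{n-1}\|_{L^2(\Omega)}+C\mathcal E(r)r^2.
\]

Up to a constant, $\mu y^{n-1}$ is the difference $u^0-u^{n-1}$. We apply Remark \ref{net} to $u^{n-1}$, with $M(z)=M$, $\mu_-=\mu/r$ and $\mu_+=C\mu R^2/r$. These amplitudes lie in $[\mu^2,\mu^{1/2}]$. Condition (a) follows from Lemma \ref{flat} and $|\mu w^{n-1}|\le C\mu r^2$. Condition (b) follows from Proposition \ref{qual} if $n_1$ is large. Condition (c) follows from the choice of $\ab$.

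Since $|y^{n-1}|\le CR^2$, Lemma \ref{step} applies with $Z=\mu\max(Z_n,r)$. For $\eta$ small and $n_1$ large, it gives $\sup_{B_r}|e_n|\le\eta_0\max(Z_n,r)$ w.o.p. On the exceptional event we use $|e_n|\le CR^2$, which is a power of $r$. Therefore
\begin{equation}\label{en}
\|e_n\|_r\le C\eta_0\big(\|\Theta_{n-1}\|_{L^2(\Omega)}+\mathcal E(r)r^2\big)+2r.
\end{equation}

\emph{Step 3: maximal regularity.} Translations act unitarily on stationary fields with the norm $\|\cdot\|$. The operator $\mathsf K$ has symbol $\mathsf k(\zeta)=\exp(-r^2\zeta\cdot\ab\zeta)$. Since $(1-\mathsf k)\sum_j\mathsf k^j\le1$, the spectral theorem, Young's inequality and \eqref{rec} give
\[
\sum_{n\le n_*}\|(1-\mathsf K)Y_n\|^2\le\sum_{n<n_*}\|e_n+f_n\|^2.
\]
Since $r^2|\zeta|^2\mathsf k^{1/2}\le C(1-\mathsf k)$, we also have
\[
r^2\|D^2\mathsf KY_n\|_r\le Cr^2\|D^2\mathsf K^{1/2}Y_n\|\le C\|(1-\mathsf K)Y_n\|.
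\]
By \eqref{rec}, Taylor's formula and stationarity,
\[
\|\Theta_{n+1}\|_{L^2(\Omega)}\le C\big(\|(1-\mathsf K)Y_n\|+\|e_n\|_r+\|f_n\|_r\big).
\]
Insert these bounds in \eqref{en}, square and sum. For small $\eta_0$, the terms containing $e_n$ can be absorbed on the left. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{esum}
\sum_{n<n_*}\|e_n\|\le CR^2\big(\eta_0\mathcal E(r)+1/r\big).
\end{equation}

\emph{Step 4: averaging $f_n$.} Let $\overline f=\EE\int_{[0,1]^d}f_1$. We claim that, for $m_1$ large and $n\le n_*$,
\begin{equation}\label{fsum}
\Big\|\sum_{j<n}\mathsf K^{n-1-j}(f_j-\overline f)\Big\|\le CR^2/r.
\end{equation}
We have $|f_j|\le Cr^2$. At a cost $CR^2/r$, we may therefore drop the terms with $(n-1-j)r^2\le R^2/r$ and cut off the kernels at distance $rR$. At the same cost we may replace $\overline f$ by the periodic function $\EE f_j$. The remaining kernels are bounded by $C(\sqrt r/R)^d$.

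Fix $x'\in[0,1]^d$ and $k\in\ZZ^d$. In the definition of $f_j(k+x')$, replace the two Cauchy problems by Dirichlet problems in $B_{r^2}(k)$ with data $U_M+\frac12x\cdot Nx$. By \eqref{expbar}, this changes $f_j(k+x')$ by at most $Cr^2e^{-cr}$. After division by $Cr^2$, the result is a translate of one $r'$-observable of $U_M$, where $r'=r^{2d+5}$. Its Lipschitz constant is at most $C/\mu\le e^{r'}$.

Apply Proposition \ref{LLN} on a cylinder of radius $3rR$, with weights proportional to the kernels. If $m_1\ge(2d+5)m/\al$, its hypothesis holds w.o.p. by Lemma \ref{flat}. The resulting error is at most
\[
Cr^2(\sqrt r/R)^d(rR)^{d+2}/r'\le CR^2/r.
\]
Integrating in $x'$ proves \eqref{fsum}.

The operator $\mathsf K$ is a contraction for $\|\cdot\|$. So \eqref{rec}, \eqref{esum} and \eqref{fsum} bound $\|Y_n-(n-1)\overline f\|$ by the right side of \eqref{esum}. Moreover $w^0(\cdot,nr^2)=Y_n+qnr^2+O(r^2)$. By the H\"older estimate at scale $R$, the function $w^0$ changes by at most $CR^2(r/R)^\al\le CR^2/r$ in time $r^2$. This proves \eqref{RG}, using the constant $q+\overline f/r^2$ at scale $R$.

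\emph{Step 5: iteration.} Given $A'$, choose $\eta_0$ with $C_2\eta_0\le m_1^{-A'}$. Let $r_0=\lceil L_\mu^{n_1}\rceil$ and $r_{j+1}=r_j^{m_1}$. Since $r_j\ge2^{m_1^j}$, \eqref{RG} gives $\mathcal E(r_j)\le Cm_1^{-A'j}$ as long as $r_j\le\mu^{-1/4}$. Let $r$ be the last $r_j$ with $r_j^m\le\mu^{-\vartheta}$. Then $m_1^j\ge cL_\mu/\log L_\mu$, so $\mathcal E(r)\le CL_\mu^{-A'/2}$.

Let $q$ be optimal at scale $r$. Since $w^0-qt$ is H\"older continuous at this scale,
\[
\EE\sup_{B_r\times[0,r^2]}|w^0-qt|\le C\mathcal E(r)^\al r^2.
\]
By comparison, $\eta_\pm(r,q)\le C\mathcal E(r)^\al$. Lemma \ref{transfer} now bounds both $|q-\qb|$ and $R^{-2}|y_{Q_R(z)}[u,q]|$ by $C(\mathcal E(r)+1/r)^\al$, for all $R\ge\mu^{-\vartheta}$ and all adapted $u$ which are $\mu^\vartheta$-close to $P_M$. Since $A'$ is arbitrary, \eqref{mono} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmF}]
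By Proposition \ref{rate} and Corollary \ref{AL}, for small $\mu$ there is $\ab_\mu(M)$ with
\[
|\Fb(M+X)-\Fb(M)-\ab_\mu(M):X|\le CL_\mu^{-A}|X|+C\mu\qquad\text{for }|X|\le c\mu^{1/4}.
\]
Taking $|X|=c\mu^{1/2}$, we see that $|\ab_\mu-\ab_{\mu'}|\le CL_\mu^{-A}$ for $\mu^2\le\mu'\le\mu$. These bounds are summable along $\mu,\mu^2,\mu^4,\dots$. So $\ab_\mu(M)$ is within $CL_\mu^{-A}$ of a limit $\ab(M)$. Taking $\mu=|X|^2$ gives
\begin{equation}\label{taylor}
|\Fb(M+X)-\Fb(M)-\ab(M):X|\le C|X|\log^{-A}(2+1/|X|).
\end{equation}
Thus $D\Fb=\ab$. Now expand $\Fb(M'+X)$ around both $M$ and $M'$, with $|X|=|M-M'|$. This gives the stated modulus.
\end{proof}

\section{The Influence of One Cell}\label{secinf}
Fix $\gamma\in(0,1)$. A \emph{profile} is a solution $\ub$ of the effective equation in a strip $\RR^d\times[t_-,t_+]$, with $T_*=t_+-t_-\ge1$, such that
\[
|D^2\ub|\le K,\qquad|D^2\ub(z)-D^2\ub(z')|\le K\big(d(z,z')/\sqrt{T_*}\big)^\gamma.
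\]
Let $u$ be the solution of \eqref{eq} which equals $\ub$ at time $t_-$. It is adapted, and $|u-\ub|\le C(t-t_-)$. We also allow $\ub=P_M$ and $u=U_M$, with $t_\pm=\pm\infty$. All sets below are intersected with the strip.

\begin{lemma}\label{prof}
Let $z$ be in the strip and $1\le R\le T_*^{1/3}$. Then w.o.p. $u$ is $R^{-\al}$-close to $P_{D^2\ub(z)}$ on $Q_R(z)$.
\end{lemma}

\begin{proof}
For $U_M$ this is part of Lemma \ref{flat}. Otherwise take $z=(0,t)$, $M=D^2\ub(z)$ and $R_0=\sqrt{t-t_-}$. For $R_0\le R'\le\sqrt{T_*}$, apply Lemma \ref{glue} in $B_{R'\log R'}\times(t_-,t]$, with
\[
\psi=\ub,\qquad\rho=\sqrt{R'},\qquad\beta=CR'\exp\big(C(t'-t_-)/R'^2+\langle x'/R'\rangle\big).
\]
The local solutions are given w.o.p. by \eqref{good}, with $\delta=C\rho^{-\al}+C(\rho/\sqrt{T_*})^\gamma$. So there is $\vartheta\in(0,1)$ such that
\[
|u-\ub|\le CR'^{\,2-\vartheta}\quad\text{in }B_{R'}\times[t_-,t],\text{ w.o.p.}
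\]
Also, $\ub$ is $C(R/\sqrt{T_*})^\gamma$-close to $P_M$ on $Q_R(z)$.

Let $R_1=R_0^{1-\vartheta/4}$. If $R\ge R_1$, we take $R'=\max(R,R_0)$. Then $R'^{\,2-\vartheta}\le R^{2-\vartheta/2}$, which proves the claim. If $R<R_1$, the same estimates show that $u$ is $C(R_1^{-\vartheta/2}+(R_1/R_0)^\gamma)$-close to $P_M$ on $Q_{R_1}(z)$. We conclude by Lemma \ref{flat}.
\end{proof}

Suppose that $t_-\le0$ and $t_+>-1$. Let $\tilde u$ be the analogue of $u$ in the medium where $\om_0$ is replaced by an independent copy. In the case of $U_M$, we normalize it so that $\tilde u=u$ for $t\le-1$. Let $v=u-\tilde u$. Let $\Sb_{s,t}$ be the solution operator for $\ab=D\Fb(D^2\ub)$. By Theorem \ref{thmF}, this field satisfies \eqref{amod} for every $A$ and all $r\le\sqrt{T_*}$. Put
\[
\mathsf g(x,t)=\hat t^{-d/2}\exp\big(-|x|/(2\sqrt{\hat t}\,)\big),\qquad\hat t=\max(t,1).
\]

\begin{proposition}\label{infl}
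There are random variables $\mathcal X$ and $\mathcal Y$, with moments of all orders bounded uniformly in the profile, such that $|v|\le\mathcal Y\mathsf g$. Moreover, for dyadic $r\ge\mathcal X$ and $r^2\le t\le t_+$,
\begin{equation}\label{duh}
|v(\cdot,t)-\Sb_{r^2,t}v(\cdot,r^2)|\le\frac{\mathcal Y}{\log r}\,\mathsf g(\cdot,t).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the unit scale.} Let $Y_0=\sup_{[-1,1]^{d+1}}|v|$. Apply Lemma \ref{prof} to $u$ and $\tilde u$ at $z=(0,\min(1,t_+))$. Then w.o.p. $[v]_{Q_R(z)}\le2R^2$. Since $v$ vanishes on a time slice of this set, $Y_0\le4R^2$ w.o.p. for $C\le R\le T_*^{1/3}$. Also $Y_0\le CT_*$. So all moments of $Y_0$ are bounded.

Outside the cube $[-1,1]^{d+1}$ we have $\LL v=0$. By \eqref{expbar}, $|v|\le CY_0e^{-|x|/r}$ for $t\le4r^2$ and every $r\ge1$. Define
\[
N_r=\max\Big(1,\ \sup_{x,\ r^2/4\le t\le r^2}r^de^{|x|/r}|v(x,t)|\Big).
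\]
Then $N_r\le C(1+Y_0)r^d$.

\emph{Step 2: one dyadic step.} Fix $A$ large. Call a dyadic $r$ with $r^2<t_+$ \emph{regular} if $u$ is $(C\log^{-A}r,\,r^{-d-2},\,r^{-1/2})$-linear on $B_{2r\log r}\times[r^2,4r^2]$. This holds w.o.p. by Remark \ref{net}. Its three conditions follow from Lemma \ref{prof}, Proposition \ref{rate} and \eqref{taylor}. Let $\mathcal X$ be the least dyadic number above $C(1+Y_0)^2$ from which all scales are regular. All its moments are bounded.

Let $r\ge\mathcal X$ and $Z=CN_rr^{-d}$. Then $r^{-d-2}\le Z/r^2\le r^{-3/2}$. For $r^2\le t\le4r^2$, put
\[
e_r(\cdot,t)=v(\cdot,t)-\Sb_{r^2,t}v(\cdot,r^2).
\]
By \eqref{expbar}, $|v|$ and $|e_r|$ are at most $Ze^{-|x|/r}$. In particular $|e_r|\le Z/r$ outside $B_{r\log r}$. Inside, Lemma \ref{step} gives $|e_r|\le CZ\log^{-4}r$ if $A$ is large. Taking the geometric mean of these bounds,
\begin{equation}\label{er}
|e_r|\le CN_r(\log r)^{-2}\,r^{-d}e^{-|x|/2r}.
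\end{equation}

\emph{Step 3: summation.} Let $\mathcal X\le r\le r'$ be dyadic, and let $r'^2\le t\le4r'^2$. Then
\[
v(\cdot,t)-\Sb_{r^2,t}v(\cdot,r^2)=e_{r'}(\cdot,t)+\sum_{r\le\rho<r'}\Sb_{4\rho^2,t}\,e_\rho(\cdot,4\rho^2),
\]
where $\rho$ is dyadic. For dyadic $\rho\le r'$, the operator $\Sb_{\rho^2,t}$ maps $\rho^{-d}e^{-|x|/\rho}$ to at most $Cr'^{-d}e^{-|x|/2r'}$. This follows from the Gaussian bound if $\rho<r'$, and from \eqref{expbar} if $\rho=r'$. Hence
\[
N_{2r'}\le CN_r+C\sum_{r\le\rho\le r'}(\log\rho)^{-2}N_\rho.
\]
The series $\sum_\rho(\log\rho)^{-2}$ converges. Gronwall's inequality gives $N_\rho\le C(1+Y_0)\mathcal X^d$ for all $\rho$. This proves that $|v|\le\mathcal Y\mathsf g$. Summing \eqref{er} over $\rho\ge r$ proves \eqref{duh}.
\end{proof}

Let $V_M$ denote $v$ in the case $u=U_M$. Then $\ab$ is constant, so $\Sb$ preserves integrals. By \eqref{duh}, the \emph{charge}
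\begin{equation}\label{charge}
\Gamma_M=\lim_{r\to\infty}\int_{\RR^d}V_M(x,r^2)\,dx
\end{equation}
exists in $L^2$, uniformly for $|M|\le K$. For fixed $r$, the integral is continuous in $M$, by \eqref{Ucont} and the bound $|V_M|\le\mathcal Y\mathsf g$. So $M\mapsto\Gamma_M$ is continuous in $L^2$.

\section{The Proof of Theorem \ref{thmCLT}}\label{secCLT}
The function $\ve^{-2}\ub(\ve x,\ve^2t)$ is a profile, and the corresponding solution is $u(x,t)=\ve^{-2}u^\ve(\ve x,\ve^2t)$. Let $v_k$ be the change in $u$ caused by resampling $\om_k$. By Proposition \ref{infl},
\begin{equation}\label{vk}
\|v_k(z)\|_{L^p(\Omega)}\le C_p\,\mathsf g(z-k),
\end{equation}
and $v_k(x,t)=0$ unless $0\le k_{d+1}<t+1$. Let $G(x,t;y,s)$ be the fundamental solution of $\partial_t-D\Fb(D^2\ub):D^2$, extended by zero for $s\ge t$. For a macroscopic point $(y,s)$, we write
\[
k=(\lfloor y/\ve\rfloor,\lfloor s/\ve^2\rfloor),\qquad M(y,s)=D^2\ub(y,s).
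\]
Shifts act on both the medium and its independent copy.

\begin{lemma}\label{loclim}
Every sequence $\ve\to0$ has a subsequence along which, for almost every $(y,s)\in\RR^d\times(0,T)$ and every $(x,t)$ with $s<t\le T$,
\[
\ve^{-d}\,v_k(x/\ve,t/\ve^2)\circ\tau_{-k}\to G(x,t;y,s)\,\Gamma_{M(y,s)}\qquad\text{in }L^2.
\]
\end{lemma}

\begin{proof}
Cover a compact subset of $\RR^d\times(0,T)$, in microscopic variables, by cylinders of radius $R=\ve^{-1/2}$. On each of them, w.o.p. $u$ and $U_M$ are both $R^{-\al}$-close to $P_M$, where $M$ is the Hessian of the profile at the top center. By (W) and \eqref{Ucont}, for every integer $L$,
\[
\EE\min\big(1,[u-U_{M(y,s)}]_{Q_{2L}(k+(0,L^2))}\big)\to0
\]
in $L^1_{\rm loc}(dy\,ds)$. Along a subsequence, this holds for almost every $(y,s)$ and all $L$. The same then holds in the resampled medium, which has the same law. Both $v_k(\cdot+k)$ and $V_M$ vanish for $t\le-1$. It follows that
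\[
v_k(\cdot+k)\circ\tau_{-k}\to V_{M(y,s)}\quad\text{locally uniformly, in probability.}
\]

Fix a dyadic $r$, and evolve $v_k$ by the linear equation from time $k_{d+1}+r^2$ to time $t/\ve^2$. We use the continuity and the Gaussian bound of $G$, and the bound $\mathcal Y\mathsf g$. They show that $\ve^{-d}$ times the result at $x/\ve$, composed with $\tau_{-k}$, converges in $L^2$ to
\[
G(x,t;y,s)\int V_{M(y,s)}(x',r^2)\,dx'.
\]
By \eqref{duh}, and since $\PP[\mathcal X>r]\le C_pr^{-p}$, this evolution changes $\ve^{-d}v_k(x/\ve,t/\ve^2)$ by at most $C(t-s)^{-d/2}/\log r$ in $L^2$. We conclude by letting $r\to\infty$ in \eqref{charge}.
\end{proof}

Order $\ZZ^{d+1}$ lexicographically, with time first. Let $\Pi_k$ be the conditional expectation given $(\om_j)_{j\le k}$, minus the one given $(\om_j)_{j<k}$. By independence, the $\Pi_k$ are mutually orthogonal projections, and $X-\EE X=\sum_k\Pi_kX$ for $X\in L^2(\Omega)$. This is clear for functions of finitely many variables, and follows in general by density. Moreover,
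\[
\Pi_ku(z)=\EE[v_k(z)\mid(\om_j)_{j\le k}].
\]
Let $\mathcal H$ be the range of $\Pi_0$, and define
\[
\zeta_M=\EE[\Gamma_M\mid(\om_j)_{j\le0}]\in\mathcal H,\qquad\sigma(M)=\|\zeta_M\|_{L^2(\Omega)}.
\]
The function $\sigma$ is continuous.

\begin{proof}[Proof of Theorem \ref{thmCLT}]
\emph{Step 1: moment bounds.} By Burkholder's inequality and \eqref{vk}, for $p\ge2$,
\[
\|u(z)-\EE u(z)\|_{L^p}^2\le C_p\sum_k\|v_k(z)\|_{L^p}^2\le C_p\sum_{1\le n\le C\ve^{-2}}n^{-d/2}.
\]
Multiplying by $\ve^4$ proves (i). Similarly, \eqref{vk} and Young's inequality give
\[
\EE\Big(\int f(x)Z^\ve(x,t)\,dx\Big)^2\le C\|f\|_{L^2}^2.
\]
So $Z^\ve(\cdot,t)$ is tight in $H^{-s}_{\rm loc}$ for $s>d/2$.

\emph{Step 2: the martingale differences.} Let $X=\sum_i\int f_i(x)Z^\ve(x,t_i)\,dx$, a finite sum with $f_i\in C_c(\RR^d)$. Put
\[
G_f(y,s)=\sum_i\int f_i(x)G(x,t_i;y,s)\,dx,\qquad
\Psi^\ve(y,s)=\ve^{-(d+2)/2}(\Pi_kX)\circ\tau_{-k}\in\mathcal H.
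\]
By \eqref{vk}, $\|\Psi^\ve(y,s)\|_{L^2(\Omega)}\le Ce^{-c|y|}$. Also $\Psi^\ve$ vanishes unless $0\le s\le T+2$. Lemma \ref{loclim} and dominated convergence give
\begin{equation}\label{Psi}
\Psi^\ve\to\Psi:=\mathbf 1_{\{s>0\}}\,G_f\,\zeta_{D^2\ub}\qquad\text{in }(L^1\cap L^2)(\RR^{d+1};\mathcal H).
\end{equation}
If $d=1$, we may take the $f_i$ to be Dirac masses. Indeed, by \eqref{vk}, the times with $|s-t_i|\le\eta$ contribute at most $C\sqrt\eta+C\ve$ to the squared $L^2$ norm of the $i$-th term.

\emph{Step 3: the central limit theorem.} For $\Psi'\in L^2(\RR^{d+1};\mathcal H)$, let $\Psi'_k$ be its mean over the macroscopic cell with index $k$. Define
\[
J_\ve\Psi'=\ve^{(d+2)/2}\sum_k\Psi'_k\circ\tau_k.
\]
The terms are orthogonal, so $J_\ve$ is a contraction into $L^2(\Omega)$. Also $X=J_\ve\Psi^\ve$.

Suppose that $\Psi'$ is a finite sum of terms $\phi(y,s)\zeta$, where $\phi\in C_c(\RR^{d+1})$ and $\zeta\in\mathcal H$ is a bounded function of finitely many $\om_j$. Then $J_\ve\Psi'$ is a sum of bounded, centered, finitely dependent variables, and its variance tends to $\|\Psi'\|^2$. So it converges in law to a centered Gaussian with this variance. Such $\Psi'$ are dense, because $\Pi_0$ preserves bounded functions of finitely many variables. By \eqref{Psi}, $X$ therefore converges in law to a centered Gaussian with variance
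\[
\int_0^T\!\!\int_{\RR^d}G_f(y,s)^2\,\sigma(D^2\ub(y,s))^2\,dy\,ds.
\]
This is the law of the same functional of
\[
Z(x,t)=\int_0^t\!\!\int_{\RR^d}G(x,t;y,s)\,\sigma(D^2\ub(y,s))\,W(dy,ds),
\]
which is the solution of \eqref{spde}. Together with Step 1, this proves (ii).

\emph{Step 4: nondegeneracy.} Take $\ub=P_M$ and $X=\int f(x)Z^\ve(x,T)\,dx$, with $\int f=1$. Let $\mathfrak s_k=-(\mathsf p'/\mathsf p)(\xi_k)$. It has mean zero and variance $I$, and $\Pi_k\mathfrak s_k=\mathfrak s_k$.

Since $\sum_k\chi(\cdot-k)=1$, adding a constant $h$ to every $\xi_k$ adds $ht$ to $u^\ve$. Suppose that we add $h$ only at the finitely many relevant sites within distance $L$ of the origin. By \eqref{expbar}, for fixed $\ve$, this changes $X$ by $h(\ve^{-(d+2)/2}T+O(e^{-cL}))$. Differentiate the expectation at $h=0$ by moving the shift onto the density, and let $L\to\infty$. We obtain
\[
T=\ve^{(d+2)/2}\sum_k\EE[X\mathfrak s_k]=\int_{\RR^{d+1}}\EE[\Psi^\ve(y,s)\,\mathfrak s_0]\,dy\,ds.
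\]
Here $G$ is a constant coefficient heat kernel, so $\int_0^T\!\int G_f=T$. By \eqref{Psi}, $\EE[\zeta_M\mathfrak s_0]=1$. The Cauchy--Schwarz inequality gives $\sigma(M)\ge I^{-1/2}$.
\end{proof}

\end{document}
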